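\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\kk}{\Bbbk}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\pD}{{}^{p}D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
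\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Divisor Correlations over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{additive divisor problem, polynomial values, function fields,
residue complex, nearby cycles, representation stability.}
\subjclass[2020]{11T55, 11N37, 14F20, 20C30}

\begin{document}

\begin{abstract}
We prove the additive divisor conjecture over $\Fq[t]$ for any number of shifts
and divisor functions of any orders, provided that the fixed field $\Fq$ is large
in terms of these data. The formula has all its lower order terms and a
power-saving error. For such fields we also solve the divisor problem for the
values of separable, absolutely irreducible polynomials of any degree. Both
results come from a bound on the symmetric group representations in the
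cohomology of certain varieties of roots, which we obtain by localizing this
cohomology along the hyperplane at infinity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Foreword}
Let $\tau_k(m)$ be the number of ordered factorizations of $m$ into $k$ factors.
The additive divisor conjecture predicts that, for distinct shifts $h_i$,
$$\sum_{m\le X}\tau_{k_1}(m+h_1)\cdots\tau_{k_s}(m+h_s)$$
equals $X$ times a polynomial in $\log X$, up to a power-saving error. See
\cite{CG01,NT19} for two shifts and \cite{Br11} for the leading term in the case
of three. The conjecture is a theorem for $s=k_1=2$ (see \cite{Dr17} and its
references), while for three shifts there are results on average over the shift
\cite{Br11,Bl17}. A companion problem concerns $\sum_{m\le X}\tau_2(F(m))$ for an
irreducible polynomial $F$. Erd\H{o}s \cite{Er52} found the order of magnitude
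of this sum. An asymptotic formula is classical for quadratic $F$ \cite{Ho63},
and finding one in higher degree is a long-standing problem.

Both questions make sense in $\Fq[t]$, where one sums over the monic polynomials
of degree $n$. When $n$ is fixed and $q\to\infty$, they were treated by Andrade,
Bary-Soroker and Rudnick \cite{ABR15}, Entin \cite{En16}, and Gorodetsky and
Sawin \cite{GS20}. These works save a bounded power of $q$, with constants
depending on $n$. The direct analogue of the classical problems has $q$ fixed and
$n\to\infty$. In this regime, Florea, Lal\'in, Malik and Sahay \cite{FLMS25}
evaluated the sum of $\tau_2(f)\tau_2(f+h)$ with wide uniformity in $h$. Sums
with two shifts are tied to the distribution of $\tau_k$ in progressions, and for
large $q$ and squarefree moduli Sawin \cite{Sa24} obtained a level of
distribution close to $1$. Sawin and Shusterman \cite{SS22a,SS22b} treated
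M\"obius correlations, twin primes and quadratic primes; see also \cite{GWX26}.
For fixed $q$, we know of no earlier asymptotic formula for a divisor sum with
three shifts, or along an irreducible polynomial of degree at least three.

\subsection{Main results}
Let $\cM_n$ be the set of monic polynomials of degree $n$ in $\Fq[t]$. For
$a\neq0$, let $\tau_k(a)$ count the ordered $k$-tuples of monic polynomials whose
product is a constant multiple of $a$. Our first result is the additive divisor
conjecture for large fixed $q$, in every characteristic.

\begin{thm}\label{t1.1}
For $s,k\ge1$ there is an effective constant $q_0(s,k)$ with the following
property. Let $q\ge q_0(s,k)$, let $1\le k_1,\dots,k_s\le k$, and let
$h_1,\dots,h_s\in\Fq[t]$ be distinct. Then there is a polynomial $Q$ of degree
$\sum_i(k_i-1)$ such that
$$\Big|\sum_{f\in\cM_n}\tau_{k_1}(f+h_1)\cdots\tau_{k_s}(f+h_s)-q^nQ(n)\Big|
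\le q^{\,n-n/(100s^2)}$$
whenever $n\ge180s^2$ and $n>\max_i\deg h_i$.
\end{thm}

The shifts may be replaced by polynomials of any degree. For a monic irreducible
$P$, we write $|P|=q^{\deg P}$, and we give the completion $O_P$ of $\Fq[t]$ its
valuation $v_P$ and its Haar probability measure.

\begin{thm}\label{t1.2}
Let $F_1,\dots,F_s\in\Fq[t,z]$ be absolutely irreducible and pairwise
non-proportional, with $\partial F_i/\partial z\ne0$. Set $d_i=\deg_zF_i$ and
$d=\sum d_i$. If $1\le k_1,\dots,k_s\le k$ and $q\ge q_0(d,k)$, then, as
$n\to\infty$,
$$\sum_{f\in\cM_n}\prod_{i=1}^s\tau_{k_i}(F_i(f))
=q^nQ(n)+O\big(q^{\,n-n/(100d^2)}\big).$$
Here $Q$ is a polynomial of degree $K=\sum_i(k_i-1)$, whose leading coefficient is
the positive number
\begin{equation}\label{1.1}
\prod_{i=1}^s\frac{d_i^{\,k_i-1}}{(k_i-1)!}\cdot
\prod_P\Big(1-\frac1{|P|}\Big)^{K}
\int_{O_P}\prod_{i=1}^s\tau_{k_i}\big(P^{v_P(F_i(z))}\big)\,dz,
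\end{equation}
the primes being ordered by degree.
\end{thm}

Both statements are special cases of Theorem \ref{t5.3}, which gives every
coefficient of $Q$, is uniform in the $F_i$, and allows shifted divisor
functions. We do not treat small $q$, and we have not tried to optimize the
exponent.

\medskip

The geometric input concerns the $n$-dimensional affine variety $Z^\circ$ of monic
polynomials $f$ of degree $n$ together with an ordering of the roots of each
$F_i(f)$. If $D_i=\deg F_i(f)$, then $\prod_iS_{D_i}$ acts on $Z^\circ$. The
irreducible representations of this group are indexed by tuples
$\lambda=(\lambda^1,\dots,\lambda^s)$ of partitions. The {\it depth} of a
partition is the number of boxes below its first row. We show that, near the top
degree, only partitions of small depth occur (see Definition \ref{d2.1} for
admissibility).

\begin{thm}\label{t1.3}
Let $F_1,\dots,F_s$ be admissible in degree $n$ over an algebraically closed
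field, and set $\kappa=\sum_iD_i-d(n-1)$. Let $b\ge0$ and $r$ be integers with
$$r>3db+\kappa,\qquad 8dr+\kappa\le n.$$
If $\lambda$ occurs in $H_c^{2n-b}(Z^\circ,\Ql)$, then $\depth\lambda^i<2r$ for
every $i$.
\end{thm}

Our starting point is the method used by Liu and Maxim \cite[Theorem 4.1]{LM17}
for characteristic varieties of hypersurface complements, which builds on
\cite{CDO03,Max06}. By Artin's vanishing theorem, twisted cohomology away from the
middle degree is controlled by a {\it residue complex} on one component of the
boundary, and the stalks of this complex are local invariants. Artin vanishing and
local product decompositions were applied to sums over $\Fq[t]$ in
\cite{SS22b,Sa24}.

In our situation the residue complex does not vanish at a general point at
infinity. We therefore repeat the localization, once for each of $r$ marked pairs
of roots. Each step either raises the degrees of the local cohomology or pins a
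root to a fixed point, and both outcomes force a vanishing range.

\subsection{Summary and applications}
Section \ref{S2} collects the facts about sheaves that we need and relates
$Z^\circ$ to divisor functions. In Section \ref{S3} we compactify $Z^\circ$ and
describe its nearby cycles at infinity. Theorem \ref{t1.3} is proved in Section
\ref{S4}. Section \ref{S5} contains the arithmetic applications. Partitions of
small depth only involve divisors of small degree, so their contribution can be
computed exactly, and Theorem \ref{t1.3} disposes of the others. For instance, if
$q$ is large and $h_1,h_2,h_3\in\Fq$ are distinct, we get (Example \ref{ex5.4})
$$\sum_{f\in\cM_n}\tau_2(f+h_1)\tau_2(f+h_2)\tau_2(f+h_3)\sim
n^3q^n\prod_P\Big(1-\frac1{|P|}\Big)^2\Big(1+\frac2{|P|}\Big).$$

\medskip

\noindent{\it Convention:} Geometry takes place over an algebraically closed field
$\kk$ in which the prime $\ell$ is invertible. Complexes are bounded and
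constructible, with $\Ql$-coefficients. Tate twists are omitted.


\section{Root varieties and factorization functions}\label{S2}
In this section, we fix our sheaf-theoretic tools and express divisor sums through
the cohomology of $Z^\circ$.

\subsection{Sheaf-theoretic preliminaries}\label{s2.1}
For a locally closed immersion $a:Y\to X$, set $R\Gamma_Y\cF=Ra_*a^!\cF$. If $Y$ is
closed, set also $\cF_Y=a_*a^*\cF$. These functors preserve $D^{\ge0}$ and do not
enlarge supports. They commute with smooth pull-back and proper push-forward, when
$Y$ is replaced by its preimage. For a subset $Y\times X_2\subset X_1\times X_2$,
they act on $\cF_1\boxtimes\cF_2$ through the first factor, by the K\"unneth
formula \cite[Th.\ finitude]{De77}.

Let $\cF\in\pD^{\ge\nu}(X)$, for the middle perversity. We use the following facts
from \cite[\S\S2.2, 4.1]{BBD82}.
\begin{itemize}
\item[(P1)] (Artin vanishing.) If $U\subset X$ is an affine open set, then
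$H^b_c(U,\cF)=0$ for $b<\nu$. Hence $H^b(X,\cF)\to H^b(X\setminus U,\cF)$ is
injective for $b<\nu$.
\item[(P2)] We have $R\Gamma_Y\cF\in\pD^{\ge\nu}$. If $Y$ is closed and is locally
cut out by one equation on the support of $\cF$, then $\cF_Y\in\pD^{\ge\nu-1}$.
\item[(P3)] If the support of $\cF$ has dimension at most $\delta$, then
$\cF\in D^{\ge\nu-\delta}$.
\end{itemize}

For $Y$ of pure dimension $m$ over a field, let $\cK_Y$ be the dualizing complex
shifted by $[-2m]$. It lies in $\pD^{\ge m}$ and is compatible with smooth
pull-back and with products. Over $\kk$, the space $H^b(Y,\cK_Y)$ is dual to
$H_c^{2m-b}(Y,\Ql)$. If $v:U\to Y$ is a dense open set with $U_{\rm red}$ smooth,
then
\begin{equation}\label{2.1}
\cH^0(\cK_Y)=v_*\Ql,
\end{equation}
because the dualizing complex of $Y\setminus U$ lies in $D^{\ge2-2m}$.

Now let $\e:Y\to\A^1$ be a function. Let $\eta$ be the generic point of the
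henselization of $\A^1$ at $0$, and let $i$ and $u$ be the inclusions of
$\{\e=0\}$ and $\{\e\ne0\}$. The stalk at $\xi$ of the nearby cycle functor $R\Psi$
is the cohomology of the {\it Milnor fiber} $Y_{(\xi)}\times\bar\eta$. This functor
commutes with smooth pull-back and proper push-forward. We also need the following
facts, for which we refer to \cite{Il94}.
\begin{itemize}
\item[(N1)] $R\Psi$ is perverse $t$-exact from the generic to the special fiber
\cite[Corollaire 4.5]{Il94}.
\item[(N2)] (Gabber.) On a fiber product over $\A^1$, we have
$R\Psi(\cF_1\boxtimes\cF_2)\cong R\Psi\cF_1\boxtimes R\Psi\cF_2$
\cite[Th\'eor\`eme 4.7]{Il94}.
\item[(N3)] The invariants $R\Psi^t\cF$ of wild inertia form a direct summand of
$R\Psi\cF$, and there is a distinguished triangle
$i^*Ru_*\cF\to R\Psi^t\cF\to R\Psi^t\cF\to$.
\end{itemize}
If $Y_\eta$ has pure dimension $m$, we write $\Psi_Y=R\Psi(\cK_{Y_\eta})$. This
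complex lies in $\pD^{\ge m}$ and in $D^{\ge0}$.

\subsection{Root varieties}\label{s2.2}
We write $F(f)$ for $F(t,f(t))$.

\begin{definition}\label{d2.1}
Polynomials $F_i=\sum_{j=0}^{d_i}c_{i,j}(t)z^j$, with $1\le i\le s$ and
$c_{i,d_i}\ne0$, are {\it admissible in degree $n$} if:
\begin{enumerate}[(a)]
\item over the algebraic closure of the ground field they are irreducible and
pairwise non-proportional, and $\partial F_i/\partial z\ne0$;
\item $\deg c_{i,j}+jn\le D_i$ for all $i$ and $j$, where $D_i=\deg F_i(t^n)$.
\end{enumerate}
We set $d=\sum d_i$ and $D=\sum D_i$.
\end{definition}

For fixed $F_i$, condition (b) holds for all large $n$, with
$D_i=d_in+\deg c_{i,d_i}$. It implies that, for every monic $f$ of degree $n$, the
polynomial $F_i(f)$ has degree $D_i$ and a leading coefficient $\gamma_i$
independent of $f$.

Fix a set of {\it labels} $L=L_1\sqcup\dots\sqcup L_s$ with $|L_i|=D_i$. The
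{\it root variety} is
$$Z^\circ=\Big\{(f,(t_\alpha)_{\alpha\in L})\ \Big|\ f\text{ monic of degree }n,\
F_i(f)=\gamma_i\prod_{\alpha\in L_i}(t-t_\alpha)\text{ for all }i\Big\}.$$
It is finite and flat over $\A^n$.

We detect depth by disjoint transpositions, a device familiar from the theory of
FI-modules (compare \cite{CE17}). Let $S^\lambda$ denote the Specht module of a
partition $\lambda$.

\begin{lem}\label{l2.2}
If $\depth\lambda\ge2r$, then there are $r$ disjoint transpositions which all act
by $-1$ on some nonzero vector of $S^\lambda$.
\end{lem}

\begin{proof}
A column of length $m$ contributes $m-1$ to the depth, and it contains at least
$(m-1)/2$ disjoint pairs of boxes. So the column group of a tableau contains $r$
disjoint transpositions. Each acts by $-1$ on the associated polytabloid.
\end{proof}

\subsection{Factorization functions}\label{s2.3}
The following dictionary is standard; see \cite{CEF14,HM19,Sa21}. Let
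$a\in\Fq[t]$ have degree $m$. Both $S_m$ and Frobenius act on the set of orderings
of the roots of $a$, listed with multiplicity. For a partition $\lambda$ of $m$,
let $\chi_\lambda(a)$ be the trace of Frobenius on the multiplicity space of
$S^\lambda$ in this permutation representation. For $x=(x_1,\dots,x_k)$, define the
{\it shifted divisor function}
$$\tau_x(a)=\sum x_1^{\deg a_1}\cdots x_k^{\deg a_k},$$
where the sum is over the tuples $(a_1,\dots,a_k)$ counted by $\tau_k(a)$. The
Frobenius-stable orbits of a Young subgroup on the orderings are the factorizations
of $a$ with prescribed degrees. Young's rule therefore gives
\begin{equation}\label{2.2}
\tau_x(a)=\sum_\lambda\chi_\lambda(a)\,s_\lambda(x),
\end{equation}
where $\lambda$ has at most $k$ rows and $s_\lambda$ is the Schur polynomial.

Let $F_1,\dots,F_s$ be admissible over $\Fq$. For a tuple $\lambda$ of partitions
of $D_1,\dots,D_s$, let $H^b_\lambda$ be the multiplicity space of
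$\boxtimes_iS^{\lambda^i}$ in $H_c^b(Z^\circ_{\overline{\mathbb F}_q},\Ql)$. The
trace formula reads
\begin{equation}\label{2.3}
T_\lambda:=\sum_{f\in\cM_n}\prod_i\chi_{\lambda^i}(F_i(f))
=\sum_b(-1)^b\operatorname{tr}(\mathrm{Frob}\mid H^b_\lambda).
\end{equation}


\section{Nearby cycles at infinity and local models}\label{S3}
In this section, we compactify $Z^\circ$, compute the lowest nearby cycle sheaf
along the boundary, and split the nearby cycles into local factors. We fix a system
over $\kk$ which is admissible in degree $n\ge4$, and we set $N=n-1$.

\subsection{Compactification}\label{s3.1}
Write $f=t^n+g$, with $g$ in the $n$-dimensional space
$V=H^0(\PP^1,\mathcal O(N))$. Let $\PP=\PP(V\oplus\kk)$, with coordinates $[g:\e]$
and hyperplane at infinity $\PP_\infty=\{\e=0\}\cong\PP^N$. Set
$$\Phi_i(z,w)=w^{d_i}F_i(t^n+z/w),\qquad \Phi=\prod_i\Phi_i.$$
We regard the coefficient of $z^jw^{d_i-j}$ in $\Phi_i$ as a section of
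$\mathcal O(D_i-jN)$. Then $\Phi_i(g,\e)$ is a nonzero section of
$\mathcal O(D_i)$ for every $(g,\e)\ne0$, and
\begin{equation}\label{3.1}
\Phi(g,0)=c\,g^d,
\end{equation}
where $c$ is a fixed nonzero section of $\mathcal O(\kappa)$ and $\kappa=D-dN$.

The form $\Phi_i$ defines a curve $C_i$ in the ruled surface of lines in
$\mathcal O(N)\oplus\mathcal O$, whose points we write as $(t,[z:w])$. This curve
does not contain the fiber over $\infty$, since $\deg F_i(t^n)=D_i$. So $C_i$ is
irreducible, and it is finite and generically \'etale over $\PP^1$. Let
$C=\bigcup C_i$. We call $x\in\PP^1$ {\it regular} if $c(x)\ne0$ and $C$ has $d$
distinct points over $x$. All but finitely many points are regular.

For $A\subset L$, let $Z_A$ be the scheme of tuples
$([g:\e],(p_\alpha)_{\alpha\in A})$, with
$p_\alpha=(t_\alpha,[z_\alpha:w_\alpha])\in C_i$ for $\alpha\in L_i$, such that
\begin{equation}\label{3.2}
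\sum_{\alpha\in A\cap L_i}[t_\alpha]\le\dv\Phi_i(g,\e)\ \text{ for all }i,\qquad
g(t_\alpha)w_\alpha=\e z_\alpha\ \text{ for all }\alpha\in A.
\end{equation}
It is finite over $\PP$. Where $\e\ne0$, the point $p_\alpha$ is determined by
$t_\alpha$, and $Z_A$ is flat over $\PP$. In particular, $Z:=Z_L$ is a projective
scheme in which $\{\e\ne0\}$ is $Z^\circ$. It may have components inside
$\{\e=0\}$, which will do no harm.

A hat denotes pull-back to the punctured cone $(V\oplus\kk)\setminus0$, on which
$\e$ is a function. A subscript $\infty$ denotes the locus $\e=0$. Thus
$\Psi_{\hat Z_A}$ is a complex in $\pD^{\ge n}$ on $\hat Z_{A,\infty}$, which is
finite over $V\setminus0$.

\subsection{The lowest nearby cycle sheaf}\label{s3.2}
Let $O$ be the henselization of $V\oplus\kk$ at a closed point $(g_0,0)$ with
$g_0\ne0$. In local arguments we choose the coordinate $t$ so that $cg_0$ does not
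vanish at $t=\infty$. Let $x$ be a regular point, and set $e=\ord_xg_0$. Each point
$p\in C$ over $x$ determines a branch $z=z_p(t)$ of $C$. Let $G_p\in O[t]$ be the
Weierstrass polynomial of $g(t)-\e z_p(t)$ at $x$. It is monic of degree $e$ and
reduces to $(t-x)^e$. The factor of $\Phi_i(g,\e)$ belonging to $x$ is the product
of the $G_p$ with $p\in C_i$. Since $z_p-z_{p'}$ is a unit for $p\neq p'$, the
$G_p$ are pairwise coprime where $\e\ne0$.

Let $W_A\subset\hat Z_A$ be the open set where the divisor
$E=\sum_{\alpha\in A}[t_\alpha]$ is supported at regular points and is disjoint
from $\dv\Phi(g,\e)-E$. We call a point of $W_{A,\infty}$ {\it balanced} if, for
every $x$ in $E$, each point of $C$ over $x$ occurs exactly $\ord_xg$ times among
the $p_\alpha$.

\begin{prop}\label{p3.1}
The Milnor fiber of $W_A$ at a closed point $\xi\in W_{A,\infty}$ is irreducible if
$\xi$ is balanced, and empty otherwise. Consequently, the balanced points form the
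support of $\Psi_{W_A}$, and $\cH^0(\Psi_{W_A})$ is the constant sheaf of rank one
on this closed set.
\end{prop}

\begin{proof}
Let $\xi$ lie over $(g_0,0)$, and let $\Omega$ be the Milnor fiber of $V\oplus\kk$
at this point. As $\e$ is smooth, $\Omega$ is normal and connected, hence
irreducible. On the henselization of $W_A$ at $\xi$, the function $t_\alpha$ is a
root of $G_{p_\alpha(\xi)}$. By \eqref{3.2} and the coprimality of the $G_p$, the
Milnor fiber at $\xi$ is empty unless $\xi$ is balanced. If $\xi$ is balanced, it
is the fiber product over $\Omega$ of the splitting schemes
$$\Omega_p=\{(t_1,\dots,t_e)\mid G_p=(t-t_1)\cdots(t-t_e)\},$$
where $p$ runs over the points of $C$ above $E$ and $e=e_p=\deg G_p$. These are
finite and flat over $\Omega$. So it suffices to show that the $G_p$ are
generically separable, with joint Galois group $\Gamma=\prod_pS_{e_p}$.

Write $g_0=(t-x)^eg_1$. The differential of $g\mapsto G_p$ at $(g_0,0)$ is
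$\dot g\mapsto\dot g/g_1$ modulo $(t-x)^e$, which is surjective as $e\le N$. Hence
the splitting scheme of $G_p$ over $O$ is the henselization of a scheme on which
$(t_1,\dots,t_e,\e)$ is a smooth map. It follows that $\Omega_p$ is irreducible
and that the $t_j$ are generically distinct, so $\Gamma$ surjects onto $S_e$.

If $e\ge2$, it also follows that $\{t_1=t_2\}$ is a nonempty divisor in $\Omega_p$,
with inertia group $\{1,(12)\}$. Let $\delta\in\Omega$ be the image of its generic
point. We claim that $G_{p'}$ has simple roots at $\delta$ for all $p'\ne p$.
Otherwise the graph of $g/\e$ would be tangent to $C$ over two distinct regular
points. Tangency at two given such points imposes four independent affine
conditions on $g$, since $n\ge4$, and the points move in a two-parameter family. So
this happens only in codimension at least two in $V_{\bar\eta}$. But $\Omega$ is
pro-\'etale over $V_{\bar\eta}$ and $\delta$ has codimension one. This proves the
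claim.

Inertia at $\delta$ thus gives an element of $\Gamma$ which is a transposition in
the factor $S_{e_p}$ and is trivial in the other factors. Its conjugates generate
that factor. This proves the first assertion. By \eqref{2.1}, the unit section then
generates the stalk of $\cH^0(\Psi_{W_A})$ at every balanced point, which gives the
second.
\end{proof}

\subsection{Product decomposition}\label{s3.3}
Where all $t_\alpha$ are finite, the conditions \eqref{3.2} depend only on the
remainder $\bar g$ of $g$ modulo $G_A=\prod_{\alpha\in A}(t-t_\alpha)$. Let $M_A$
be the scheme of tuples $(\bar g,\e,(p_\alpha)_{\alpha\in A})$ with
$t_\alpha\ne\infty$ and $\deg\bar g<|A|$ which satisfy these conditions. We call it
the {\it local model} of $A$. If $|A|\le n$, then $V\to\kk[t]/(G_A)$ is surjective.
So the part of $\hat Z_A$ where all $t_\alpha$ are finite is open in an affine
space bundle over $M_A$, and it is smooth over $M_A$. The generic fiber of $\e$ on
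$M_A$ then has pure dimension $|A|$.

Let $\xi$ be a closed point of $\hat Z_\infty$, lying over $g_0$. The {\it cluster}
of $\xi$ at $x\in\PP^1$ is the set of labels $\alpha$ with $t_\alpha(\xi)=x$. By
\eqref{3.1} it has $\ord_xc+d\ord_xg_0$ elements. We call it {\it ordinary} if $x$
is regular and $\ord_xg_0=1$.

\begin{prop}\label{p3.2}
Let $\xi$ be a closed point in the support of $\Psi_{\hat Z}$. Let
$A=\bigsqcup_jA_j\subset L$, where each $A_j$ is a union of clusters of $\xi$.
Assume that $|A|\le n$ and that all nonempty clusters outside $A$ are ordinary.
Then the map from $\hat Z$ to the fiber product of the $M_{A_j}$ over $\A^1$ is
smooth at $\xi$. Near $\xi$, the complex $\Psi_{\hat Z}$ is the pull-back of
$\boxtimes_j\Psi_{M_{A_j}}$.
\end{prop}

\begin{proof}
The point $\xi$ lies in the closure of $\{\e\ne0\}$. By Proposition \ref{p3.1}, the
labels of an ordinary cluster at $x$ therefore correspond bijectively to the points
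$p\in C$ over $x$. For such a label, the second equation in \eqref{3.2} has a
unique solution over $O$ passing through $p$, given by the root of the linear
polynomial $G_p$. The part of the first condition which concerns $x$ then holds
automatically. Hence $\hat Z\to\hat Z_A$ is \'etale at $\xi$.

We saw that $\hat Z_A\to M_A$ is smooth. Near $\xi$ the $G_{A_j}$ are pairwise
coprime, so the Chinese remainder theorem identifies $M_A$ there with the fiber
product of the $M_{A_j}$. The last assertion follows from (N2).
\end{proof}

\begin{remark}
No description of the factors $\Psi_{M_{A_j}}$ is needed beyond Proposition
\ref{p3.1}. They may be wildly ramified, and this is why the characteristic plays
no role.
\end{remark}


\section{Vanishing results}\label{S4}
In this section, we prove Theorem \ref{t1.3}. After renumbering the $F_i$, it is
enough to bound the depth of $\lambda^1$.

\subsection{The residue complex}\label{s4.1}
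Fix $r$ disjoint pairs $\{\alpha_l,\alpha_l'\}\subset L_1$, whose elements we call
{\it marks}. Let $\sigma_l$ be the transposition of the $l$-th pair, and let
$H=\langle\sigma_1,\dots,\sigma_r\rangle$. A superscript $-$ denotes the direct
summand on which every $\sigma_l$ acts by $-1$. Let $\varpi:Z\to X=Z/H$ be the
quotient map, and let $u:Z^\circ\to Z$ be the inclusion.

\begin{definition}
The {\it residue complex} is $\cR=(\varpi_*Ru_*\cK_{Z^\circ})^-|_{X_\infty}$.
\end{definition}

The complex $(\varpi_*Ru_*\cK_{Z^\circ})^-$ lies in $\pD^{\ge n}$, and
$X\setminus X_\infty$ is affine. So $\cR\in\pD^{\ge N}$ by (P2). Duality and (P1)
give an injection
\begin{equation}\label{4.1}
\big(H_c^{2n-b}(Z^\circ,\Ql)^-\big)^\vee\hookrightarrow H^b(X_\infty,\cR)
\qquad\text{for }b<n.
\end{equation}

\subsection{Localization along a pair of roots}\label{s4.2}
Let $S=\Sym^2C_1$. This is an irreducible projective surface, smooth at $p+p'$
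whenever $p$ and $p'$ lie over regular points. For $x\in\PP^1$, let $S_x\subset S$
be the curve of pairs with at least one member over $x$. The $l$-th pair of marks
defines a proper map
$$\pi_l=p_{\alpha_l}+p_{\alpha_l'}:X_\infty\to S.$$

\begin{definition}\label{d4.2}
A {\it localization along the $l$-th pair} is a functor $\Theta$ of one of the
following five types. We write $\pi=\pi_l$.
\begin{itemize}
\item[(0)] $\Theta\cF=R\Gamma_Y\cF$, where
$Y=\pi^{-1}\big(S_{x_j}\setminus(S_{x_1}\cup\dots\cup S_{x_{j-1}})\big)$ for some
points $x_1,\dots,x_j\in\PP^1$. The {\it site} of $\Theta$ is
$\{x_1,\dots,x_j\}$.
\end{itemize}
In the other types, $y=p+p'$ is a closed point of $S$, the points $p,p'$ lie over
regular points $x,x'$, and the {\it site} of $\Theta$ is $\{x,x'\}$. In types (3)
and (4), $T\subset S$ is a reduced closed curve having $y$ as a smooth point.
\begin{itemize}
\item[(1)] $\Theta\cF=\cF_{\pi^{-1}(y)}[-1]$.
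\item[(2)] $\Theta\cF=\cF_{\pi^{-1}(y)}$, where $p=p'$.
\item[(3)] $\Theta\cF=(R\Gamma_{\pi^{-1}(T)}\cF)_{\pi^{-1}(y)}$, where $p=p'$ or
$x\ne x'$.
\item[(4)] $\Theta\cF=(R\Gamma_{\pi^{-1}(T)}\cF)_{\pi^{-1}(y)\cap\{\ord_xg\ge2\}}$,
where $p\ne p'$ and $x=x'$.
\end{itemize}
\end{definition}

Note that $g(x)=0$ on $\pi^{-1}(y)$, by \eqref{3.1}. Hence, by (P2), a localization
of type (0) preserves $\pD^{\ge\nu}$, and the others map it into $\pD^{\ge\nu-2}$.
The next lemma says that nonvanishing in low degrees survives some localization.

\begin{lem}\label{l4.3}
Let $\cF\in\pD^{\ge\nu}(X_\infty)$ have nonzero cohomology in some degree $\le b$,
where $b<\nu-1$. Fix $l$ and a finite set $\Sigma\subset\PP^1$. Then there is a
localization $\Theta$ along the $l$-th pair, either of type {\rm(0)} or with site
disjoint from $\Sigma$, such that $H^j(X_\infty,\Theta\cF)\ne0$ for some $j\le b$.
\end{lem}

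\begin{proof}
Assume that no such $\Theta$ exists. Set $\cN=R\pi_*\cF$, and choose a reduced
closed curve $T\subset S$ outside which $\cN$ has lisse cohomology sheaves. Enlarge
$\Sigma$ so that it contains all non-regular points and so that
$$S'=S\setminus\bigcup_{x\in\Sigma}S_x$$
contains no singular point of $T$.

The closed set $S\setminus S'$ has a filtration by closed subsets whose successive
differences are the sets appearing in type (0). So $\cN$ has no cohomology with
supports in $S\setminus S'$ in degrees $\le b$, and $H^j(S',\cN)\ne0$ for some
$j\le b$. By proper base change and type (1), all stalks of $\cN$ on $S'$ lie in
degrees $\ge b$. Hence $j=b$, and $\cH^b(\cN)$ has a nonzero section $\theta$ over
$S'$.

By type (2), the germ of $\theta$ at a point $2p\in S'$ is zero. So $\theta$
vanishes on a nonempty open set, and therefore on all of the connected set
$S'\setminus T$. Thus $\theta$ is a section of $\cH^b(R\Gamma_T\cN)$ over $S'$. It
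has a nonzero germ at some closed point $y\in T\cap S'$, which means that
$$H^b(X_\infty,\cF')\ne0,\qquad\text{where }
\cF'=(R\Gamma_{\pi^{-1}(T)}\cF)_{\pi^{-1}(y)}\in\pD^{\ge\nu-1}.$$
By type (3), we must have $y=p+p'$ with $p\ne p'$ over the same point $x$.

Now $\pi^{-1}(y)$ is finite over the hyperplane $\{g(x)=0\}$ of $\PP_\infty$, so
its open subset $\{\ord_xg=1\}$ is affine. By (P1), the restriction of $\cF'$ to
$\{\ord_xg\ge2\}$ still has nonzero $H^b$. This restriction is a localization of
$\cF$ of type (4), a contradiction.
\end{proof}

The formulas of Definition \ref{d4.2} also define functors on $\hat Z_{A,\infty}$,
for any $A$ containing the $l$-th pair. There the types (1)--(4) gain one degree.

\begin{lem}\label{l4.4}
Let $A$ contain the $l$-th pair, and let $\Theta$ be a localization along this
pair. If $\Theta$ has type {\rm(1)}, {\rm(3)} or {\rm(4)}, then
$\Theta\Psi_{W_A}\in D^{\ge1}$. If $\Theta$ has type {\rm(2)}, then $\sigma_l$
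fixes the support of $\Theta\Psi_{W_A}$ pointwise, and the summand on which it acts
by $-1$ lies in $D^{\ge1}$.
\end{lem}

\begin{proof}
Type (1) is clear, since $\Psi_{W_A}\in D^{\ge0}$. For type (2), Proposition
\ref{p3.1} shows that $\cH^0(\Psi_{W_A})$ is generated by the unit section, which
is $\sigma_l$-invariant.

For type (3), the complex $\Theta\Psi_{W_A}$ lies in $\pD^{\ge n-1}$ by (P2). At a
balanced point of $\pi^{-1}(y)$ we have $\dv g\ge[x]+[x']$, both when $x\ne x'$ and
when $p=p'$. So the support has dimension at most $n-2$, and (P3) applies.

For type (4), let $\xi\in\pi^{-1}(y)$ be a balanced point over $g_0$, with
$\ord_xg_0\ge2$. The stalk $\cH^0(\Theta\Psi_{W_A})_\xi$ consists of the germs of
locally constant functions on the balanced locus which are supported in
$\pi^{-1}(T)$. We must show that $\pi^{-1}(T)$ contains no neighborhood of $\xi$ in
this locus. Consider the deformation
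$$g=\frac{(t-x_1)(t-x_2)}{(t-x)^2}\,g_0,$$
with $(x_1,x_2)$ in an \'etale neighborhood of $(x,x)$. On each branch of $C$ over
$x$, let one label follow $x_1$ and one follow $x_2$, and keep all other labels
fixed. We may let $\alpha_l$ follow $x_1$ and $\alpha_l'$ follow $x_2$. This is a
family of balanced points through $\xi$ whose image in $S$ has dimension two. So it
is not contained in $\pi^{-1}(T)$.
\end{proof}

\subsection{The bound on the depth}\label{s4.3}

\begin{proof}[Proof of Theorem \ref{t1.3}]
The hypotheses give $r\ge1$, $b<r/3$ and $n\ge8r$. Suppose that some $\lambda$ with
$\depth\lambda^1\ge2r$ occurs in $H_c^{2n-b}(Z^\circ,\Ql)$. Choose the marks as in
Lemma \ref{l2.2}. Then $H^b(X_\infty,\cR)\ne0$ by \eqref{4.1}. We derive a
contradiction in four steps.

\medskip

\noindent{\it Step 1: Localization along all the pairs.}
Apply Lemma \ref{l4.3} successively for $l=1,\dots,r$, starting from $\cR$ and
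taking for $\Sigma$ the union of the earlier sites. This is allowed because
$b<N-2r-1$. We obtain a functor $\Theta=\Theta_r\cdots\Theta_1$ such that
$\cF=\Theta\cR$ has nonzero cohomology in some degree $\le b$.

Let $\Sigma_l$ be the site of $\Theta_l$. Let $J$ be the set of those $l$ for which
$\Theta_l$ is not of type (0), and set $m=|J|$. Then
\begin{equation}\label{4.2}
\cF\in\pD^{\ge N-2m},\qquad
\Sigma_l\cap\Sigma_{l'}=\emptyset\ \text{ for }l\in J\text{ and }l'<l.
\end{equation}

\medskip

\noindent{\it Step 2: The support of $\cF$.}
For each $l$ there is a point $x_l\in\Sigma_l$ such that $\cF$ is supported in
$\pi_l^{-1}(S_{x_l})$. The pairs are disjoint, so \eqref{3.1} and \eqref{3.2} show
that
$$[x_1]+\dots+[x_r]\le\dv c+d\,\dv g$$
on the support of $\cF$. This forces $\dv g$ to contain a fixed effective divisor
of degree at least $(r-\kappa)/d$. Hence the support has dimension at most
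$N-(r-\kappa)/d$, and (P3) gives
\begin{equation}\label{4.3}
b\ge\frac{r-\kappa}{d}-2m.
\end{equation}

\medskip

\noindent{\it Step 3: The stalks of $\cF$.}
Let $B\subset X_\infty$ be the closed set where $g$ has fewer than $N-6r$ simple
regular roots. We claim that $\cF\in D^{\ge m}$ outside $B$.

This can be checked on the cone $\hat X=\hat Z/H$. By (N3), we may replace $\cR$ by
$(\varpi_*\Psi_{\hat Z})^-$. So let $\xi$ be a closed point in the support of
$\Theta\Psi_{\hat Z}$ which does not lie over $B$. We must show that the part of
$(\Theta\Psi_{\hat Z})_\xi$ on which the stabilizer of $\xi$ in $H$ acts by the
sign lies in degrees $\ge m$.

Let $A$ be the union of the clusters of $\xi$ which are not ordinary or which
contain a mark. The former have at most $\kappa+6dr$ labels in total, and the
remaining ones at most $2dr$. So $|A|\le n$. For $l\in J$, let $A_l$ be the union
of the clusters at the points of $\Sigma_l$. Since localizations do not enlarge
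supports, the $l$-th pair sits at the point $y$ which defines $\Theta_l$. Hence
$A_l$ contains this pair and $A_l\subset A$. The $A_l$ are disjoint by \eqref{4.2}.
Let $A_0$ be the rest of $A$. By Proposition \ref{p3.2}, near $\xi$ the complex
$\Psi_{\hat Z}$ is a smooth pull-back of
$$\Psi_{M_{A_0}}\boxtimes\mathop{\boxtimes}_{l\in J}\Psi_{M_{A_l}}.$$

We now follow the action of $\Theta$ on this product. For $l\in J$, the subsets
defining $\Theta_l$ are given near $\xi$ by conditions on the $p_\alpha$ with
$\alpha\in A_l$. This includes the condition $\ord_xg\ge2$, which says that at
least $2d$ of these points lie over $x$. So $\Theta_l$ acts on the $l$-th factor
alone.

For $l'\notin J$, the functor $\Theta_{l'}$ is a composite of functors $R\Gamma_Y$,
where $Y$ is $\pi_{l'}^{-1}(S_x)$ or its complement and $x\in\Sigma_{l'}$. Near
$\xi$, such a set depends only on the marks in the cluster at $x$. So $R\Gamma_Y$
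acts on the $l$-th factor if $x\in\Sigma_l$ with $l\in J$, and on the $0$-th factor
otherwise. In the first case, $l'>l$ by \eqref{4.2}.

Thus the $l$-th factor is acted on first by $\Theta_l$ and then by functors
$R\Gamma_Y$, while the $0$-th factor is acted on only by functors $R\Gamma_Y$.
Taking stalks, we get
$$(\Theta\Psi_{\hat Z})_\xi\cong E_0\otimes\bigotimes_{l\in J}E_l,
\qquad E_0\in D^{\ge0}.$$
The image of $\xi$ in $\hat Z_{A_l}$ lies in $W_{A_l}$, which is smooth over
$M_{A_l}$ at that point. So the conclusion of Lemma \ref{l4.4} holds on a
neighborhood of the image of $\xi$ in $M_{A_l,\infty}$. The functors $R\Gamma_Y$
preserve $D^{\ge1}$. Therefore $E_l\in D^{\ge1}$ if $\Theta_l$ has type (1), (3) or
(4). If it has type (2), then $\sigma_l$ fixes $\xi$ and acts through $E_l$ alone,
and its $(-1)$-eigenspace on $E_l$ lies in $D^{\ge1}$. The claim follows.

\medskip

\noindent{\it Step 4: Conclusion.}
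Suppose that the roots of $g$ which are multiple or non-regular have total
multiplicity $e$. Then $g$ has at most $N-e/2$ distinct regular roots. Hence
$\dim B\le N-3r$. By \eqref{4.2}, (P2) and (P3), the complex $R\Gamma_B\cF$ lies in
degrees $\ge3r-2m\ge m$. Together with Step 3, this shows that
$H^j(X_\infty,\cF)=0$ for $j<m$. So $b\ge m$, and \eqref{4.3} yields
$3db\ge r-\kappa$. This contradicts the hypothesis on $r$.
\end{proof}

\begin{remark}
The irreducibility of $C_1$ was used in Lemma \ref{l4.3}, where it makes
$S'\setminus T$ connected. It cannot be omitted. If $F_1=z(z+1)$, then the
components of $Z^\circ$ correspond to the $n$-element subsets of $L_1$, and the
partition $(n,n)$ already occurs in $H_c^{2n}(Z^\circ,\Ql)$.
\end{remark}


\section{Correlations of divisor functions}\label{S5}
In this section, we deduce Theorems \ref{t1.1} and \ref{t1.2}. Let
$F_1,\dots,F_s\in\Fq[t,z]$ be admissible in degree $n$, and assume that
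\begin{equation}\label{5.1}
n\ge180d^2,\qquad D\le dn+\frac n{40d}.
\end{equation}
Let $1\le k_i\le k$ and $K=\sum(k_i-1)$. Throughout the section, $q$ is large in
terms of $d$ and $k$. The constants $B_1,B_2,\dots$ and all implied constants are
effective and depend only on $d$ and $k$.

\subsection{Partitions of large depth}\label{s5.1}
Set $r=\lfloor n/(9d)\rfloor$.

\begin{prop}\label{p5.1}
Suppose that each $\lambda^i$ has at most $k$ rows and that some $\lambda^i$ has
depth at least $2r$. Then $|T_\lambda|\le B_1^n\,q^{\,n-n/(80d^2)}$.
\end{prop}

\begin{proof}
By \eqref{5.1} we have $\kappa\le d+n/(40d)$. This gives $8dr+\kappa\le n$ and
$$r-\kappa\ge\frac{31n}{360d}-1-d\ge\frac{3n}{40d}.$$
So Theorem \ref{t1.3} shows that $H_\lambda^{2n-b}=0$ for $b<n/(40d^2)$. By
Deligne's theorem \cite[Corollaire 3.3.4]{De80}, the eigenvalues of Frobenius on
$H^j_\lambda$ have absolute value at most $q^{j/2}$. In view of \eqref{2.3}, it
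remains to bound $\sum_j\dim H^j_\lambda$.

The representation $\boxtimes_iS^{\lambda^i}$ has a nonzero vector fixed by the
Young subgroup of shape $\lambda$. The invariants of this subgroup in
$H_c^*(Z^\circ,\Ql)$ form the compactly supported cohomology of the variety
$$\Big\{(f,(a_{i,j}))\ \Big|\ a_{i,j}\text{ monic of degree }\lambda^i_j,\
F_i(f)=\gamma_i\prod_ja_{i,j}\Big\}\subset\A^{n+D}.$$
Its equations have degree at most $\max(d,k)$. Wan and Zhang \cite[\S1.1]{WZ25}
proved that a closed subset of $\A^M$ defined by equations of degree at most
$\delta$ has total compactly supported Betti number less than $3(24\delta+12)^M$.
As $n+D\le(d+2)n$, the result follows.
\end{proof}

\subsection{The singular series}\label{s5.2}
Let $y=(y^1,\dots,y^s)$, where $y^i=(y_{i,1},\dots,y_{i,k_i-1})$. For monic
polynomials $a=(a_{i,j})$, indexed in the same way, let $\delta(a)$ be the density
of those $f\in\Fq[t]$ for which $\prod_ja_{i,j}$ divides $F_i(f)$ for every $i$.
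Define the power series
$$\cE(y)=\sum_a\delta(a)\prod_{i,j}y_{i,j}^{\deg a_{i,j}},\qquad
\fS(y)=\cE(y)\prod_{i,j}(1-y_{i,j}).$$
By the Chinese remainder theorem and the identity $\prod_P(1-u^{\deg P})=1-qu$, we
have $\fS=\prod_P\fS_P$, where
$$\fS_P(y)=\prod_{i,j}\Big(1-\frac{y_{i,j}^{\deg P}}{|P|}\Big)
\int_{O_P}\prod_i\tau_{(1,y^i)}\big(P^{v_P(F_i(z))}\big)\,dz.$$

\begin{lem}\label{l5.2}
Let $R=q^{1/(4d)}$. The product $\prod_P\fS_P$, grouped by degree, converges
uniformly on the polydisc $|y_{i,j}|\le R$, and $|\fS|\le B_2^n$ there. Moreover,
$\fS(1,\dots,1)>0$.
\end{lem}

\begin{proof}
The polynomial $F=\prod F_i$ is primitive and separable in $z$. Call $P$ {\it bad}
if it divides the leading coefficient or the discriminant of $F$. There are $O(n)$
bad primes.

Over a finite extension of $O_P$, the polynomial $F$ is a product of $d$ primitive
linear factors. If $v_P(F(z))\ge e\ge1$, then one of them has valuation at least
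$e/d$ at $z$, and its leading coefficient is then a unit. So this event has measure
at most $d|P|^{-e/d}$. Consequently the integral in $\fS_P$ is at most
$d(1-|P|^{-3/(4d)})^{-K}$ in absolute value. Hence the bad primes contribute a
factor $\exp(O(n))$.

Let $P$ be a good prime of degree $m$, and let $\rho_i(P)$ be the number of roots
of $F_i$ modulo $P$. No two of the $F_i$ share a root modulo $P$. By Hensel's
lemma, $P^e$ divides $F_i(z)$ with probability $\rho_i(P)|P|^{-e}$ for $e\geq 1$.
Since $|y_{i,j}|^m\le|P|^{1/4}$, we get
$$\log\fS_P(y)=\sum_{i,j}\big(\rho_i(P)-1\big)\frac{y_{i,j}^m}{|P|}
+O\big(|P|^{-3/2}\big).$$
The curve $F_i=0$ is absolutely irreducible, has geometric genus at most $dD$, and
is smooth over the good primes. Weil's bound for its points over $\mathbb F_{q^m}$
shows that the sum of $\rho_i(P)-1$ over the good primes of degree $m$ is
$O(nq^{m/2})$. So these primes contribute $O(nq^{-m/4})$ to the logarithm, which
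proves the convergence and the bound. At $y=(1,\dots,1)$ every factor is positive,
and the last assertion follows.
\end{proof}

\subsection{The asymptotic formula}\label{s5.3}
Let $x=(x^1,\dots,x^s)$, where $x^i=(x_{i,1},\dots,x_{i,k_i})$ has entries of
absolute value $1$. For $1\le j\le k_i$, let $x^i[j]$ be the tuple of ratios
$x_{i,j'}/x_{i,j}$ with $j'\ne j$. Lemma \ref{l5.2} continues $\cE$
meromorphically. So, when each $x^i$ has distinct entries, we may set
\begin{equation}\label{5.2}
M(x)=\sum_{j_1=1}^{k_1}\cdots\sum_{j_s=1}^{k_s}
x_{1,j_1}^{D_1}\cdots x_{s,j_s}^{D_s}\;\cE\big(x^1[j_1],\dots,x^s[j_s]\big).
\end{equation}

\begin{thm}\label{t5.3}
Let $q\ge q_0(d,k)$, and let $F_1,\dots,F_s$ be admissible in degree $n$ and
satisfy \eqref{5.1}. Then $M$ extends continuously to all $x$ with entries of
absolute value $1$, and
$$\Big|\sum_{f\in\cM_n}\prod_{i=1}^s\tau_{x^i}(F_i(f))-q^nM(x)\Big|
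\le q^{\,n-n/(100d^2)}.$$
\end{thm}

\begin{proof}
We expand both sides in Schur polynomials, using the bialternant formula
\cite[I.3]{Mac95}.

\medskip

\noindent{\it Step 1: The main term.}
The series $\fS$ is symmetric in each $y^i$, so we can write
$$\fS(y)=\sum_\mu\fS_\mu\prod_is_{\mu^i}(y^i),$$
where $\mu^i$ runs over the partitions with at most $k_i-1$ rows. Each $\fS_\mu$ is
a signed sum of $O(1)$ Taylor coefficients of total degree $|\mu|=\sum|\mu^i|$. By
Lemma \ref{l5.2} and Cauchy's estimates,
\begin{equation}\label{5.3}
|\fS_\mu|\le B_3^nR^{-|\mu|}.
\end{equation}
Let $\mu^i[D_i]$ be the integer vector $(D_i-|\mu^i|,\mu^i)\in\Z^{k_i}$, and define
$s_{\mu^i[D_i]}$ by the bialternant formula. This is zero or, up to sign, an
irreducible character of $U(k_i)$. By Weyl's dimension formula, its absolute value
at $x^i$ is at most $(D+2|\mu|+k)^{k^2}$. Expanding the determinant along the row
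of the first exponent gives, for $x^i$ with distinct entries,
$$s_{\mu^i[D_i]}(x^i)=\sum_{j=1}^{k_i}
\frac{x_{i,j}^{D_i}\,s_{\mu^i}(x^i[j])}{\prod_{j'\ne j}(1-x_{i,j'}/x_{i,j})}.$$
Comparing with \eqref{5.2}, we obtain
\begin{equation}\label{5.4}
M(x)=\sum_\mu\fS_\mu\prod_is_{\mu^i[D_i]}(x^i).
\end{equation}
By \eqref{5.3}, this series converges uniformly, and so it extends $M$
continuously. We have $R\ge2$ and $r\ge n/(10d)$. Hence the terms in which some
$|\mu^i|\ge2r$ contribute at most $B_4^nR^{-2r}\le B_4^nq^{-n/(20d^2)}$.

\medskip

\noindent{\it Step 2: Partitions of small depth.}
Suppose that $|\mu^i|<2r$ for all $i$. Then $|\mu|\le n$, and each
$\lambda^i=\mu^i[D_i]$ is a partition, because $D_i\ge n\ge4r$. Multiply
\eqref{2.2} by the Vandermonde determinant and set the first variable equal to $1$.
This shows that, for $a$ of degree $D_i$, the number $\chi_{\lambda^i}(a)$ is the
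coefficient of $s_{\mu^i}(y^i)$ in
$$\tau_{(1,y^i)}(a)\prod_j(1-y_{i,j}).$$
The set $\cM_n$ is equidistributed modulo every polynomial of degree at most $n$.
So the average of $\prod_i\tau_{(1,y^i)}(F_i(f))$ over $\cM_n$ agrees with $\cE(y)$
in total degrees $\le n$. It follows that $T_\lambda=q^n\fS_\mu$.

\medskip

\noindent{\it Step 3: Conclusion.}
By \eqref{2.2}, the sum in the theorem equals
$\sum_\lambda T_\lambda\prod_is_{\lambda^i}(x^i)$. By Step 2, the terms in which
all depths are less than $2r$ agree with the corresponding terms of $q^nM(x)$. For
the others we use Proposition \ref{p5.1} and the bound
$\sum_\lambda\prod_i|s_{\lambda^i}(x^i)|\le k^D$. Together with Step 1, this bounds
the total error by $B_5^nq^{\,n-n/(80d^2)}$. The theorem follows once
$q\ge B_5^{400d^2}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1.1} and \ref{t1.2}]
Take all $x_{i,j}=1$. By \eqref{5.4} and Weyl's dimension formula,
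\begin{equation}\label{5.5}
M(1,\dots,1)=\sum_\mu\fS_\mu\prod_{i=1}^s\Big(s_{\mu^i}(1,\dots,1)
\prod_{j=1}^{k_i-1}\frac{D_i-|\mu^i|-\mu^i_j+j}{j}\Big).
\end{equation}
The $\fS_\mu$ do not depend on $n$, and they decay exponentially in $|\mu|$. So
\eqref{5.5} is a polynomial in $D_1,\dots,D_s$, with top term
$\fS(1,\dots,1)\prod_iD_i^{k_i-1}/(k_i-1)!$. Substituting
$D_i=d_in+\deg c_{i,d_i}$ defines $Q(n)$, and its leading coefficient is
\eqref{1.1} by Lemma \ref{l5.2}.

For fixed $F_i$, the hypotheses of Theorem \ref{t5.3} hold for all large $n$. This
gives Theorem \ref{t1.2}. For $F_i=z+h_i$ with $\deg h_i<n$, we have $d=s$ and
$D_i=n$, and the hypotheses hold as soon as $n\ge180s^2$. This gives Theorem
\ref{t1.1}.
\end{proof}

\begin{example}\label{ex5.4}
Let $F_i=z+h_i$, where the $h_i$ are distinct constants. No prime divides two of
the values $f+h_i$, so with $u=1/|P|$ we have
$$\fS_P(1,\dots,1)=(1-u)^K\Big(1-s+\sum_{i=1}^s(1-u)^{1-k_i}\Big).$$
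For $s=3$ and $k_1=k_2=k_3=2$, this equals $(1-u)^2(1+2u)$, which gives the formula
stated in the introduction. For $s=2$, it equals
$(1-u)^{k_1-1}+(1-u)^{k_2-1}-(1-u)^{k_1+k_2-2}$. These are the Euler factors
predicted over the integers in \cite{Br11} and \cite{NT19}, at the primes dividing
no difference of two shifts.
\end{example}

\begin{example}
Let $F$ be separable and absolutely irreducible of degree $d$ in $z$, for instance
$F=z^d+z+t$ with $d\ge3$. Let $\rho(a)$ be the number of roots of $F$ modulo $a$.
For $q\ge q_0(d,2)$, Theorem \ref{t1.2} gives
$$\sum_{f\in\cM_n}\tau_2(F(f))=q^n(a_1n+a_0)+O\big(q^{\,n-n/(100d^2)}\big)$$
as $n\to\infty$, where $a_0$ is a constant and
$$a_1=d\prod_P\Big(1-\frac1{|P|}\Big)\sum_{e\ge0}\frac{\rho(P^e)}{|P|^e}.$$
\end{example}


\end{document}
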